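\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}

\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\renewcommand{\t}{\mathfrak t}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\kk}{\Bbbk}
\newcommand{\cB}{\mathscr B}
\newcommand{\cC}{\mathscr C}
\newcommand{\cD}{\mathscr D}
\newcommand{\cE}{\mathscr E}
\newcommand{\cL}{\mathscr L}
\newcommand{\cN}{\mathscr N}
\newcommand{\cO}{\mathscr O}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Fr}{Fr}

\newtheorem{thm}{Theorem}
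\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{example}[thm]{Example}

\title{Isomorphisms of finite $W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 {\it Mathematics Subject Classification}: 17B35, 16D90, 17B08.}

\begin{document}

\begin{abstract}
Let $e$ be a nilpotent element of a complex simple Lie algebra $\g$.
Brundan and Goodwin showed that the associated finite $W$-algebra
depends only on the pair $(\g,e)$. We prove the converse: unless $e$ is
regular, the pair can be recovered from the algebra, and even from its
module category. We also classify the central quotients of finite
$W$-algebras up to isomorphism and up to Morita equivalence, for all
central characters and all orbits outside a short list in the non-simply
laced types. For $e=0$ this extends to every simple Lie algebra the
theorems of Dixmier and Hodges on $\mathfrak{sl}_2$. For $e$ subregular
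it solves both problems for the quantizations of all Kleinian
singularities.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to decide when two finite $W$-algebras
are isomorphic. These algebras originate in Kostant's work on Whittaker
vectors \cite{Ko}, and were attached to arbitrary nilpotent orbits by
Premet \cite{P1}; see also \cite{GG}. Their central quotients include the
quotients of enveloping algebras by minimal primitive ideals, and the
noncommutative deformations of Kleinian singularities from \cite{H2,CBH}.

We begin with the definition. Let $\g$ be a simple Lie algebra over
$\C$, identified with $\g^*$ by the Killing form, and let $e\in\g$ be
nilpotent. A grading $\g=\bigoplus_{j\in\R}\g_j$ with $e\in\g_2$ is
{\em good} if the centralizer of $e$ lies in $\bigoplus_{j>-1}\g_j$. Put
$\chi=(e,\cdot)$, and let $\m$ be the sum of $\bigoplus_{j<-1}\g_j$ and a
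subspace of $\g_{-1}$ that is Lagrangian for $\chi([\cdot,\cdot])$. The
{\em finite $W$-algebra} is
$$
H=\End_{U(\g)}(Q)^{\mathrm{op}},\qquad\text{where }
Q=U(\g)\otimes_{U(\m)}\C_\chi .
$$
Up to isomorphism, $H$ is independent of the Lagrangian subspace by Gan
and Ginzburg \cite{GG}, and of the good grading by Brundan and Goodwin
\cite[Theorem 1]{BG}. So it depends only on $(\g,e)$. For $e=0$ it is
$U(\g)$. For $e$ regular it is a polynomial algebra in $\rk\g$ variables
\cite{Ko}.

Our first theorem says that there are no other coincidences. Throughout,
$(\g',e')$ is a second such pair, primes mark the objects attached to
it, and Morita equivalences are linear over the ground field.

\begin{thm}\label{thm1}
The following are equivalent:
\begin{itemize}
\item[(i)] $H$ and $H'$ are isomorphic;
\item[(ii)] $H$ and $H'$ are Morita equivalent;
\item[(iii)] some isomorphism $\g\to\g'$ maps $e$ to $e'$, or else $e$
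and $e'$ are both regular and $\rk\g=\rk\g'$.
\end{itemize}
\end{thm}

The finer question concerns central quotients. Let $\t$ be a Cartan
subalgebra, $W$ the Weyl group, $\Lambda\subset\t^*$ the weight lattice
and $\rho$ the half sum of the positive roots. The center of $H$ is the
center $Z(\g)$ of $U(\g)$; see the footnote to \cite[Question 5.1]{P2}.
For $\lambda\in\t^*$, let $H_\lambda$ be the quotient of $H$ by the
central character of the Verma module of highest weight $\lambda-\rho$.
It depends only on the orbit $W\lambda$.

Call $(\g,e)$ {\em ordinary} if $e$ is not regular and is not in the
following list, which is taken from Lehn, Namikawa and Sorger
\cite{LNS}:
\begin{itemize}
\item[-] the subregular orbit in types $B_r$ $(r\geq2)$, $F_4$ and $G_2$;
\item[-] the orbits with two Jordan blocks in type $C_r$ $(r\geq 2)$;
\item[-] the orbit of dimension $8$ in type $G_2$.
\end{itemize}
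Thus $(\g,0)$ is always ordinary, and so is every non-regular pair in
the simply laced types. By an {\em isomorphism of pairs}
$\sigma:(\g,e)\to(\g',e')$ we mean an isomorphism of Dynkin diagrams for
which the induced map $\g\to\g'$ takes the orbit of $e$ to that of $e'$.
It identifies $\t^*$ with $\t'^*$.

\begin{thm}\label{thm2}
Suppose both pairs are ordinary. Then $H_\lambda\cong H'_{\lambda'}$ if
and only if $\sigma(\lambda)\in W'\lambda'$ for some isomorphism of pairs
$\sigma$.
\end{thm}

Say that $\lambda,\mu\in\t^*$ are {\em aligned} if $\lambda-\mu\in\Lambda$
and, for each root $\alpha$ with $\langle\lambda,\alpha^\vee\rangle\in\Z$,
the integers $\langle\lambda,\alpha^\vee\rangle$ and
$\langle\mu,\alpha^\vee\rangle$ are both positive, both zero or both
negative. This is the condition under which a translation functor is an
equivalence. The next theorem says that translation accounts for all
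Morita equivalent central quotients.

\begin{thm}\label{thm3}
Suppose both pairs are ordinary. Then $H_\lambda$ and $H'_{\lambda'}$ are
Morita equivalent if and only if $\sigma(\lambda)$ is aligned with an
element of $W'\lambda'$ for some isomorphism of pairs $\sigma$.
\end{thm}

Some restriction on the pairs is needed in these two theorems: for the
first two families in the list, the central quotients also arise from
simply laced Lie algebras of larger rank \cite{ACET,AT}. We do not work
out the classification of central quotients for the listed orbits.

Several special cases were known. That $U(\g)$ determines $\g$ was shown
by Polo \cite{Po}. For $\g=\mathfrak{sl}_2$, Theorem~\ref{thm2} is due to
Dixmier \cite{Di} and Theorem~\ref{thm3} to Hodges \cite{H1}. For
quantizations of Kleinian singularities, the isomorphism problem was
solved in type $A$ by Bavula and Jordan \cite{BJ} and in type $D$ by Levy
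\cite{Le}. The Morita problem in type $A$ was raised by Hodges \cite{H2}.
Tikaradze \cite{Ti} solved it for generic parameters, and treated the
other Kleinian singularities for very generic parameters. Filtered
quantizations of nilpotent Slodowy slices are classified in \cite{ACET}.
The difficulty here is that an isomorphism need not respect any
filtration, and that $\lambda$ is arbitrary.

The proofs go by reduction modulo a prime $p$. The idea of studying
isomorphisms through the large center which then appears is due to
Tsuchimoto \cite{Ts} and to Belov-Kanel and Kontsevich \cite{BK}, and it
is also the method of \cite{Ti}. That center depends only on
$\lambda^p-\lambda$, so it says nothing about a rational $\lambda$. We
choose the reduction so that $\lambda^p-\lambda$ vanishes. The center is
then the coordinate ring of the nilpotent Slodowy slice $X$, and we show
in section~\ref{s2} that this variety determines an ordinary pair. To
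find $\lambda$, we restrict the algebra to a surface in $X$ transverse to
the subregular orbit. There it becomes the endomorphism algebra of a
reflexive module over a Kleinian singularity, and the multiplicities of
the indecomposable summands are the coordinates of a point in an alcove.
Sections~\ref{s3} and \ref{s4} show that this point is $\lambda$, up to
the extended affine Weyl group. This is suggested by Jantzen's dimension
formulae for subregular modules \cite{Ja}; our proof uses the Azumaya
algebras of \cite{BMR}. In section~\ref{s5} we show that a Morita
equivalence keeps the point in its facet and moves it by an amount
bounded independently of $p$. This bound allows the return to
characteristic zero.

\section{Slodowy slices}\label{s2}

From now on we use the Dynkin grading of an $\mathfrak{sl}_2$-triple
$(e,h,f)$, which we take to be rational with respect to a Chevalley
basis. The varieties below are then defined over a localization of $\Z$.
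In this section the ground field $\kk$ is either $\C$ or
$\overline{\F}_p$ with $p$ {\em large}. This means large enough for
finitely many constructible properties (smoothness, normality,
irreducible components, Betti numbers, intersection numbers) to be the
same as over $\C$. The bound depends only on the two pairs. We use the
following notation:
\begin{itemize}
\item[-] $G$ is the simply connected group with Lie algebra $\g$, and
$\Delta$ is the set of simple roots;
\item[-] $\cB$ is the flag variety and $N=\dim\cB$;
\item[-] a {\em line of type $\alpha\in\Delta$} is a fiber of the
projection from $\cB$ to the variety of minimal parabolic subgroups of
type $\alpha$;
\item[-] $\cL(\nu)$, for $\nu\in\Lambda$, is the line bundle of degree
$\langle\nu,\alpha^\vee\rangle$ on the lines of type $\alpha$;
\item[-] $\pi:T^*\cB\to\cN$ is the Springer resolution of the nilpotent
cone, with fibers $\cB_x$;
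\item[-] $S=e+\ker\ad f$, $X=S\cap\cN$ and $\wt X=\pi^{-1}(X)$;
\item[-] $2d=\dim G\cdot e$ and $n=N-d$.
\end{itemize}

The action map $G\times S\to\g$ is smooth, and we recall the standard
consequences from \cite{Sl,CG}. The variety $X$ is normal and irreducible
of dimension $2n$. It meets exactly the nilpotent orbits whose closure
contains $e$, and $\wt X\to X$ is a resolution with trivial canonical
bundle. If $G\cdot x$ has codimension $2j$ in $\cN$ then $\dim\cB_x=j$.
In particular $e$ is the only point of $X$ with an $n$-dimensional fiber.
The {\em Kazhdan grading} is a positive grading of $\kk[S]$ and $\kk[X]$,
and the corresponding torus action contracts $\wt X$ onto $\cB_e$.

Assume for the rest of the section that $e$ and $e'$ are not regular.
The singular locus of $X$ is then the closure of the non-empty set of
subregular points. For $\alpha\in\Delta$, let $D_\alpha\subset\wt X$ be
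the set of pairs $(\mathfrak b,x)$ such that the line of type $\alpha$
through $\mathfrak b$ lies in $\cB_x$. Equivalently, the
$\alpha$-coordinate of $x$ in the nilradical of $\mathfrak b$ vanishes.
So $D_\alpha$ is a smooth divisor and
\begin{equation}\label{div}
\cO(D_\alpha)\cong\cL(-\alpha).
\end{equation}
The union of the $D_\alpha$ is the exceptional locus of $\wt X\to X$. By
the formula for $\dim\cB_x$, each of its components dominates a component
of the singular locus.

Let $Y$ be a component of the singular locus, $F$ its function field,
$K$ an algebraic closure of $F$, and $x\in Y(F)$ the generic point.
Choose $2n-2$ functions on $S_F$ that restrict to local coordinates on
$Y_F$ centered at $x$. Their zero set is a transverse slice to the
subregular orbit. Let $\Sigma$ be the spectrum of the completed local
ring at $x$ of its intersection with $X_K$, and put
$\wt\Sigma=\Sigma\times_X\wt X$. We call $\Sigma$ a {\em transverse
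surface}. This notion depends only on the variety $X$.

By \cite[\S6]{Sl}, $\Sigma$ is a Kleinian singularity with minimal
resolution $\wt\Sigma$. The set $\cC$ of exceptional curves consists of
lines, every type occurs, and the dual graph is given by this table:
$$
\begin{array}{c|ccccccc}
\g&A_r&B_r&C_r&D_r&E_r&F_4&G_2\\\hline
\Sigma&A_r&A_{2r-1}&D_{r+1}&D_r&E_r&E_6&D_4
\end{array}
$$
By transversality, $D_\alpha$ pulls back to the sum of the lines of type
$\alpha$ in $\cC$, each with multiplicity one. The group $\Aut(K/F)$ acts
on $\Sigma$ and $\wt\Sigma$. Its orbits on $\cC$ correspond to the prime
exceptional divisors over $Y$. The intersection form on $\Z\cC$ is
negative definite, so a divisor supported on the exceptional locus of
$\wt X$ is determined by its degrees on the curves in $\cC$, as $Y$
varies.

\begin{lem}\label{irr}
The pair $(\g,e)$ is ordinary if and only if the second Betti number of
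$\cB_e$ equals $\rk\g$. In that case each $D_\alpha$ is irreducible, and
$\Aut(K/F)$ is transitive on the lines of each type in $\cC$.
\end{lem}

\begin{proof}
We may work over $\C$. By the last remark, the components of the
divisors $D_\alpha$ have linearly independent classes in
$H^2(\wt X,\Q)=H^2(\cB_e,\Q)$. So the restriction map
$H^2(\cB,\Q)\to H^2(\cB_e,\Q)$ is injective by (\ref{div}). It is
bijective exactly for the ordinary pairs by
\cite[Theorems 1.2 and 1.3]{LNS}. For these there are at most $\rk\g$
components altogether, which gives the other assertions.
\end{proof}

\begin{lem}\label{bez}
There is a constant $\kappa$, independent of $p$, such that a non-zero
function $z\in\kk[X]$ of Kazhdan degree at most $j$ vanishes to order at
most $\kappa j$ along every prime divisor of $\wt X$.
\end{lem}

\begin{proof}
Embed $S$ and $\cB$ in projective spaces, and $\wt X\subset S\times\cB$
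by the Segre map. Let $\kappa$ be the degree of the closure. As $z$ is
given by a polynomial on $S$ of ordinary degree at most $j$, we can write
$z=z_0/\ell^j$, where $z_0$ is a form of degree $j$ and $\ell$ is a
linear form not vanishing on the given divisor. Now apply B\'ezout's
theorem to $z_0$.
\end{proof}

\begin{thm}\label{tor}
Let $\varphi:X\to X'$ be an isomorphism of varieties.
\begin{itemize}
\item[(i)] It lifts to an isomorphism $\wt\varphi:\wt X\to\wt X'$.
\item[(ii)] If both pairs are ordinary, there is an isomorphism of pairs
$\sigma$ such that $\wt\varphi(D_\alpha)=D'_{\sigma(\alpha)}$ for all
$\alpha\in\Delta$.
\item[(iii)] If $\rk\g=\rk\g'$, the two pairs are isomorphic.
\end{itemize}
\end{thm}

\begin{proof}
(i) Over the local ring of a point of codimension two, $\wt X$ is the
minimal resolution, since its canonical bundle is trivial. So $\varphi$
lifts over an open set containing all points of codimension at most two.
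The lift $\wt\varphi$ is an isomorphism in codimension one. Write
$2\rho=\sum m_\alpha\alpha$ and $D=\sum m_\alpha D_\alpha$. This is the
only divisor supported on the exceptional locus that has degree $-2$ on
all exceptional curves of all transverse surfaces. Hence $\wt\varphi$
takes $D$ to $D'$. By (\ref{div}), $\cO(-D)=\cL(2\rho)$ is ample, so
$\wt X=\operatorname{Proj}\bigoplus_{j\geq0}H^0(\wt X,\cO(-jD))$. The same
holds for $\wt X'$, and $\wt\varphi$ identifies the two graded rings.

(ii) By Lemma~\ref{irr}, the formula
$\wt\varphi(D_\alpha)=D'_{\sigma(\alpha)}$ defines a bijection
$\sigma:\Delta\to\Delta'$. The degree of $D_\alpha$ on a line in the
generic fiber of $D_\beta$ is $-\langle\alpha,\beta^\vee\rangle$. So
$\sigma$ is an isomorphism of Dynkin diagrams. Use it to identify $\g$
with $\g'$. Then $\wt\varphi^*\cL(\nu)\cong\cL(\nu)$ for $\nu$ in the root
lattice, and $\wt\varphi(\cB_e)=\cB_{e'}$, these being the only
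$n$-dimensional fibers. Thus the polynomials
$$
\nu\longmapsto c_1(\cL(\nu))^n\cdot[V],\qquad
V\text{ a component of }\cB_e,
$$
are the same for $e$ and $e'$. They do not depend on the characteristic.
Over $\C$ they span the image of $H_{2n}(\cB_e)$ in
$H_{2n}(\cB)\subseteq\C[\t^*]$. This is the irreducible representation of
$W$ attached by the Springer correspondence to the orbit of $e$ with its
trivial local system; see \cite[\S\S3.6, 6.5]{CG}. The Springer
correspondence is injective, so $e$ and $e'$ are conjugate.

(iii) By (i) we have $\cB_e\cong\cB_{e'}$. So by Lemma~\ref{irr} either
both pairs are ordinary, and (ii) applies, or neither is. In the second
case, the table shows that $\g$ is determined by its rank and the type of
$\Sigma$. For a given $\g$, the orbits listed in the introduction have
distinct dimensions, so the orbit of $e$ is determined by $\dim X$.
\end{proof}

We end the section by comparing weights with line bundles on
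$\wt\Sigma$. The Picard group $\wh\Lambda$ of $\wt\Sigma$ is the lattice
dual to $\Z\cC$. The elements $\beta\in\Z\cC$ with $\beta\cdot\beta=-2$
form a simply laced root system $\wh\Phi$ with base $\cC$. Its Weyl group
$\wh W$ is generated by the reflections $s_\beta(a)=a+(a\cdot\beta)\beta$.
Restriction of line bundles gives an embedding
$\iota:\Lambda\to\wh\Lambda$, with
$$
\iota(\nu)\cdot C=\langle\nu,\alpha^\vee\rangle
\qquad\text{for $C\in\cC$ of type $\alpha$.}
$$
Its image consists of the $a$ for which $a\cdot C$ depends only on the
type of $C$. We extend $\iota$ linearly to $\t^*$.

\begin{lem}\label{fold}
For each root $\alpha$ of $\g$ there is $\beta\in\wh\Phi$ such that
$\langle\lambda,\alpha^\vee\rangle=\iota(\lambda)\cdot\beta$ for all
$\lambda\in\t^*$. If $\iota(\mu)\in\wh W\iota(\lambda)$ then
$\mu\in W\lambda$.
\end{lem}

\begin{proof}
For $\alpha\in\Delta$, the lines of type $\alpha$ in $\cC$ are disjoint
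and their sum is $-\iota(\alpha)$ by (\ref{div}). So $\iota$ intertwines
$s_\alpha$ with the product of the reflections in these lines. This
reduces the first assertion to simple roots, where it is clear. For the
second, order $\C$ lexicographically. We may assume that $\lambda$ and
$\mu$ are dominant for this order. Then $\iota(\lambda)$ and $\iota(\mu)$
are dominant and conjugate, hence equal.
\end{proof}

\section{Rigid bundles}\label{s3}

Keep the surface $\Sigma$. We recall the McKay correspondence in the
form given in \cite{AV,KV,VdB}. Let $\theta=\sum_{C\in\cC}\delta_CC$ be
the highest root of $\wh\Phi$. For a reflexive module $E$ on $\Sigma$,
the sheaf $\wt E=\pi^*E/\mathrm{torsion}$ is a vector bundle, and we put
$$
c(E)=c_1(\wt E)\in\wh\Lambda .
$$
The indecomposable reflexive modules are $\cO_\Sigma$ and modules $E_C$
for $C\in\cC$, where $E_C$ has rank $\delta_C$ and $c(E_C)$ is the
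fundamental weight dual to $C$. So if $E$ has rank $r$, then $E_C$ occurs
in $E$ with multiplicity $c(E)\cdot C$, and $\cO_\Sigma$ occurs with
multiplicity $r-c(E)\cdot\theta$. In other words, $c(E)/r$ lies in the
closed {\em fundamental alcove}
$$
\{a\mid a\cdot C\geq0\text{ for all }C\in\cC,\ a\cdot\theta\leq1\},
$$
and the facet containing it records which indecomposables occur in $E$.

Let $E_\bullet=\cO_\Sigma\oplus\bigoplus_CE_C$ and
$\Pi=\End(\wt E_\bullet)=\End_\Sigma(E_\bullet)$. The functor
$\mathrm{RHom}(\wt E_\bullet,-)$ is an equivalence from the bounded
derived category of coherent sheaves on $\wt\Sigma$ to that of finitely
generated $\Pi$-modules. It takes $\wt E$ to the projective module
$\Hom_\Sigma(E_\bullet,E)$. The algebra $\Pi$ has global dimension two.
For a simple module $L$ and any finitely generated module $T$ we have
$$
\Ext^1(L,L)=0,\qquad\Ext^i(L,T)\cong\Ext^{2-i}(T,L)^*.
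$$

The next lemma says that the Chern class of a rigid bundle can be read
off, up to the affine Weyl group, away from the exceptional curves. The
proof adapts the argument by which Iyama and Reiten classified tilting
modules over $2$-Calabi--Yau algebras \cite[\S6]{IR}.

\begin{lem}\label{rigid}
Let $\cE$ be a vector bundle of rank $r$ on $\wt\Sigma$ with
$\Ext^1(\cE,\cE)=0$. Let $E$ be the reflexive module of its sections over
the complement of the exceptional curves. Then
$$
c(E)\in\wh Wc_1(\cE)+r\,\Z\cC .
$$
\end{lem}

\begin{proof}
Twisting $\cE$ by a divisor in $\Z\cC$ changes neither $E$ nor the
assertion. Some such divisor is ample, so we may assume that $\cE$
corresponds to a module $T=\Hom(\wt E_\bullet,\cE)$. This is a submodule
of finite colength in the projective module
$\overline T=\Hom_\Sigma(E_\bullet,E)$, and $\Ext^1(T,T)=0$. We show by
induction on the colength that every submodule $T$ with these two
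properties satisfies $c_1(\overline T)\in\wh Wc_1(T)+r\,\Z\cC$. Here Chern
classes are those of the corresponding complexes on $\wt\Sigma$. Note
that submodules of $\overline T$ have projective dimension at most one.

Suppose $T\neq\overline T$. Choose a simple submodule $L$ of
$\overline T/T$, and let $T_1/T\cong L^m$ be the sum of all submodules
isomorphic to $L$. Since $\Hom(L,\overline T)=\Ext^1(L,\overline T)=0$,
the connecting map $\Hom(L,L^m)\to\Ext^1(L,T)$ is bijective. So
$\Ext^1(L,T)$ and $\Ext^1(T,L)$ have dimension $m>0$. A surjection
$T\to L$ would induce a surjection $\Ext^1(T,T)\to\Ext^1(T,L)$, which is
impossible. Hence $\Hom(T,L)=0$, and dually $\Ext^2(L,T)=0$.

The long exact sequences for $0\to T\to T_1\to L^m\to0$ now give
$$
\Ext^1(L,T_1)=0,\qquad\dim\Ext^2(L,T_1)=m,\qquad\dim\Ext^1(T,T_1)=m^2,
$$
and an exact sequence
$$
0\to\Ext^1(T_1,T_1)\to\Ext^1(T,T_1)\to\Ext^2(L^m,T_1)\to0 .
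$$
Therefore $\Ext^1(T_1,T_1)=0$, and the induction hypothesis applies to
$T_1$.

The module $L$ corresponds to a complex supported on the exceptional
curves. Its first Chern class $\beta\in\Z\cC$ is a root, because
$-\beta\cdot\beta=\sum_i(-1)^i\dim\Ext^i(L,L)=2$. By the Riemann--Roch
theorem,
$$
-m=\sum_i(-1)^i\dim\Ext^i(T,L)\equiv-c_1(T)\cdot\beta\pmod r .
$$
So $c_1(T_1)=c_1(T)+m\beta$ lies in $s_\beta(c_1(T))+r\Z\beta$, which
completes the induction.
\end{proof}

\section{Reduction modulo $p$}\label{s4}

Let $M$ be the unipotent group with Lie algebra $\m$. By \cite{GG}, the
action map $M\times S\to e+\m^\perp$ is an isomorphism, and for the
Kazhdan filtrations
$$
\gr Q=\C[M\times S],\qquad\gr H=\C[S],\qquad\gr H_\lambda=\C[X].
$$
All of this is defined over a localization of $\Z$. So for $p$ large and
$\kk=\overline{\F}_p$ we obtain reductions $U_\kk$, $Q_\kk$ and $H_\kk$ of
$U(\g)$, $Q$ and $H$ with the same properties. For $\lambda\in\Lambda$,
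let $U_{\kk,\lambda}$ and $H_{\kk,\lambda}$ be the quotients by the
corresponding character of the Harish-Chandra center. They depend only on
$\lambda$ modulo $p$. The algebra $H_{\kk,\lambda}$ is a domain, as
$\gr H_{\kk,\lambda}=\kk[X]$.

Our varieties are defined over $\F_p$, so we identify them with their
Frobenius twists. The $p$-center of $U_\kk$, generated by the elements
$x^p-x^{[p]}$, is then $\kk[\g]$. Let $\cD_\lambda$ be the sheaf of
crystalline differential operators on $\cL(\lambda-\rho)$. We need the
following facts from \cite[\S2.2, \S2.3, Proposition 3.4.1 and
Theorem 5.1.1]{BMR}, which hold for every $\lambda\in\Lambda$.
\begin{itemize}
\item[-] $\cD_\lambda$ is an Azumaya algebra of degree $p^N$ on $T^*\cB$.
Its restriction to the zero section is the endomorphism algebra of
$\Fr_*\cL(\lambda-\rho)$.
\item[-] $\pi_*\cD_\lambda=U_{\kk,\lambda}$ as algebras over $\kk[\cN]$,
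and $R^i\pi_*\cD_\lambda=0$ for $i>0$.
\item[-] $\cD_\lambda$ splits on the formal neighborhood of each Springer
fiber.
\end{itemize}
Moreover $U_{\kk,\lambda}$ is a maximal Cohen--Macaulay module over
$\kk[\cN]$, since its associated graded module is $\Fr_*\kk[\cN]$. Put
$$
A_\lambda=U_{\kk,\lambda}\otimes_{\kk[\cN]}\kk[X].
$$
As $X$ is cut out of $\cN$ by a regular sequence, $A_\lambda$ is maximal
Cohen--Macaulay over $\kk[X]$. It is Azumaya of degree $p^N$ at the
regular nilpotent points. Since $X$ is normal, its center is $\kk[X]$.

The first part of the next lemma is a form of the Morita theorem of
Premet \cite{P1,P3} and Topley \cite{To}.

\begin{lem}\label{mat}
We have $A_\lambda\cong\Mat_{p^d}(H_{\kk,\lambda})$, so the center of
$H_{\kk,\lambda}$ is $\kk[X]$. If $0\neq y\in H_{\kk,\lambda}$ has Kazhdan
degree at most $j$, then the reduced norm of the diagonal matrix
$y\cdot1\in A_\lambda$ is a non-zero function on $X$ of Kazhdan degree at
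most $jp^{N-1}$.
\end{lem}

\begin{proof}
The $p$-center acts on $Q_\kk$ through $\kk[e+\m^\perp]$, and a
homogeneous function $z$ acts with symbol $\Fr^*z$. In particular $Q_\kk$
is free over $\kk[e+\m^\perp]$. Let $U_S$ and $Q_S$ be the restrictions of
$U_\kk$ and $Q_\kk$ to $S$. Then $\gr Q_S=\kk[M_1\times S]$, where $M_1$
is the Frobenius kernel of $M$. So $Q_S$ is a free right $H_\kk$-module
of rank $p^d$. Also $(\gr Q_S)^{\m}=\kk[S]=\gr H_\kk$, so
$\End_{U_S}(Q_S)^{\mathrm{op}}=H_\kk$. At each point of $S$, the fiber of
$U_S$ is a direct sum of copies of the fiber of $Q_S$, by
\cite[Theorem 2.3]{P1} and \cite[Lemma 2.2]{P3}. Hence $Q_S$ is a
projective generator for $U_S$, and
$U_S=\End_{H_\kk}(Q_S)\cong\Mat_{p^d}(H_\kk)$. Passing to central
quotients gives the first assertion.

By the description of symbols, a function on $X$ of degree $i$ has degree
$pi$ as an element of $H_{\kk,\lambda}$. The division ring of fractions
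of $H_{\kk,\lambda}$ has degree $p^n$ over its center. The Kazhdan degree
extends to a homomorphism from its multiplicative group to $\Z$. By
Wedderburn's factorization theorem, $\Nrd(y)$ is a product of $p^n$
conjugates of $y$. So it has degree at most $jp^n$ in $H_{\kk,\lambda}$,
and at most $jp^{n-1}$ as a function. The reduced norm of $y\cdot1$ is
$\Nrd(y)^{p^d}$.
\end{proof}

Now suppose that $e$ is not regular. Let $\Sigma$ be a transverse surface
and let $A_{\lambda,\Sigma}$ be the pullback of $A_\lambda$ to $\Sigma$.

\begin{thm}\label{local}
Let $\lambda\in\Lambda$.
\begin{itemize}
\item[(i)] There is a reflexive module $E$ with
$A_{\lambda,\Sigma}\cong\End_\Sigma(E)$ whose isomorphism class as an
$A_{\lambda,\Sigma}$-module is fixed by $\Aut(K/F)$.
\item[(ii)] If $E$ is any reflexive module with
$A_{\lambda,\Sigma}\cong\End_\Sigma(E)$ as $\cO_\Sigma$-algebras, then $E$
has rank $p^N$ and $c(E)=p^{N-1}a$ for some
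$a\in\wh W\iota(\lambda)+p\wh\Lambda$.
\end{itemize}
\end{thm}

\begin{proof}
By the splitting property and Grothendieck's existence theorem, the
pullback of $\cD_\lambda$ to $\wt\Sigma$ is the endomorphism algebra of a
vector bundle $\cE$ of rank $p^N$. Near a subregular point the fibers of
$\pi$ have dimension at most one, so $R^1\pi_*$ commutes with base change
there. Hence $\Ext^1(\cE,\cE)=0$.

Next we compute $c_1(\cE)$. An Azumaya algebra of degree $p^N$ on
$\mathbb P^1$ is the endomorphism algebra of a vector bundle. The degree
of this bundle is well defined modulo $p^N$, and its residue is constant
in connected families. Let $C\in\cC$ have type $\alpha$. Scaling the
cotangent fibers deforms $C$ to a line of type $\alpha$ in the zero
section. By the Grothendieck--Riemann--Roch theorem,
$$
c_1\bigl(\Fr_*\cL(\lambda-\rho)\bigr)=p^{N-1}(\lambda-p\rho).
$$
So $c_1(\cE)\cdot C\equiv p^{N-1}\langle\lambda,\alpha^\vee\rangle$ modulo
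$p^N$. After twisting $\cE$ by a line bundle, we have
$$
c_1(\cE)=p^{N-1}\iota(\lambda).
$$

For (i), let $E$ be the module of sections of $\cE$ off the exceptional
curves. The algebras $A_{\lambda,\Sigma}$ and $\End_\Sigma(E)$ agree off
the closed point and are both Cohen--Macaulay, so they are equal. The
conjugate of $\cE$ by an element of $\Aut(K/F)$ is another splitting
bundle for $\cD_\lambda$. As a $\cD_\lambda$-module it is therefore the
twist of $\cE$ by a line bundle. This line bundle is trivial, because
$c_1(\cE)$ is invariant and $\wh\Lambda$ is torsion free.

For (ii), the module $E$ agrees off the closed point with a twist of
$\cE$ by a line bundle. The line bundle extends to the regular scheme
$\wt\Sigma$. The resulting twist of $\cE$ is still rigid, and its first
Chern class lies in $p^{N-1}\iota(\lambda)+p^N\wh\Lambda$. Now apply
Lemma~\ref{rigid}.
\end{proof}

\section{Alcoves and equivalences}\label{s5}

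We return to $\C$, and first deal with the sufficiency of the conditions
in the three theorems. For Theorems~\ref{thm1} and \ref{thm2} it follows
from the results of \cite{Ko,GG,BG} recalled in the introduction. For
Theorem~\ref{thm3} we need the following known consequence of the
translation principle.

\begin{lem}\label{trans}
If $\lambda$ and $\mu$ are aligned, then $H_\lambda$ and $H_\mu$ are
Morita equivalent.
\end{lem}

\begin{proof}
Applying an element of $W$, we may assume that neither weight takes a
negative integer value on a positive coroot. The two weights have the
same stabilizer in $W$. By \cite[Theorem 4.1]{BeG}, translation then
gives mutually inverse Harish-Chandra bimodules between the central
quotients $U(\g)_\lambda$ and $U(\g)_\mu$. There is an exact monoidal
functor from Harish-Chandra $U(\g)$-bimodules to $H$-bimodules which
respects both actions of $Z(\g)$ and takes $U(\g)$ to $H$
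\cite{Gi,Lo1}. It takes our two bimodules to mutually inverse bimodules
between $H_\lambda$ and $H_\mu$.
\end{proof}

For the converses, suppose that $e$ and $e'$ are not regular and that $P$
is an invertible $(H'_{\lambda'},H_\lambda)$-bimodule. As a right module,
$P$ is projective and non-zero. So there are homomorphisms of right
modules
\begin{equation}\label{maps}
H_\lambda\longrightarrow P\longrightarrow H_\lambda
\end{equation}
whose composite is left multiplication by some $y\neq0$. Let $j$ be the
Kazhdan degree of $y$. If $P$ comes from an isomorphism of algebras, we
take $y=1$ and $j=0$.

Let $\Omega\subset\C$ be the finite set of all numbers
$\iota(\lambda)\cdot\beta$ and $\iota'(\lambda')\cdot\beta'$, for
$\beta\in\wh\Phi$ and $\beta'\in\wh\Phi'$. It contains the coordinates of
$\lambda$ and $\lambda'$. The two algebras, the bimodule $P$, its
inverse, the two pairings between these bimodules and the maps
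(\ref{maps}) are described by finitely many generators and identities.
So they are defined over a finitely generated subring $R\subset\C$
containing $\Omega$. Enlarge $R$ so that the following become units:
\begin{itemize}
\item[-] all primes that are not large;
\item[-] one non-zero coefficient of $y$ in a monomial basis;
\item[-] all non-zero numbers $u-v+i$, with $u,v\in\Omega$, $i\in\Z$ and
$|i|\leq5\kappa j$.
\end{itemize}
Here $\kappa$ is the constant from Lemma~\ref{bez}. The ring $R$ maps to
a number field, and infinitely many primes split completely in that
field. So we can fix a homomorphism $R\to\F_p$ for some prime $p$,
necessarily large. By construction,
\begin{equation}\label{lift}
u-v+i\mapsto0\ \Longrightarrow\ u-v+i=0
\qquad(u,v\in\Omega,\ i\in\Z,\ |i|\leq5\kappa j).
\end{equation}

Choose $\bar\lambda\in\Lambda$ and $\bar\lambda'\in\Lambda'$ whose
coordinates have the same images in $\F_p$ as those of $\lambda$ and
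$\lambda'$. Base change gives an invertible
$(H'_{\kk,\bar\lambda'},H_{\kk,\bar\lambda})$-bimodule $P_\kk$. Morita
equivalent algebras have the same center, so by Lemma~\ref{mat} we get an
isomorphism of varieties over $\kk$,
\begin{equation}\label{phi}
\varphi:X\longrightarrow X'.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm1}]
It remains to show that (ii) implies (iii). A Morita equivalence between
$H$ and $H'$ identifies their centers, so $\rk\g=\rk\g'$. It induces a
Morita equivalence between any $H_\lambda$ and some $H'_{\lambda'}$. Now
$e$ is regular if and only if $H_\lambda$ is finite dimensional, which is
a Morita invariant property. So we may assume that neither $e$ nor $e'$
is regular. Then Theorem~\ref{tor}(iii) applies to (\ref{phi}).
\end{proof}

Assume from now on that both pairs are ordinary. Applying
Theorem~\ref{tor}(ii) to (\ref{phi}) gives an isomorphism of pairs
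$\sigma$, which we use to identify the root systems and weights of $\g$
and $\g'$. In particular $N=N'$ and $d=d'$. Choose a transverse surface
$\Sigma$ for $X$. Through $\varphi$ it is also a transverse surface for
$X'$. Each curve in $\cC$ has the same type from both points of view, so
$\iota=\iota'$.

\begin{lem}\label{key}
There are $a,b\in\iota(\Lambda)$ with the following properties:
\begin{itemize}
\item[(i)] $a\in\wh W\iota(\bar\lambda)+p\wh\Lambda$ and
$b\in\wh W\iota(\bar\lambda')+p\wh\Lambda$;
\item[(ii)] $a/p$ and $b/p$ lie in the same facet of the closed
fundamental alcove;
\item[(iii)] $|(b-a)\cdot C|\leq5\kappa j$ for all $C\in\cC$.
\end{itemize}
\end{lem}

\begin{proof}
Write $A=A_{\bar\lambda,\Sigma}$ and $A'=A'_{\bar\lambda',\Sigma}$. By
Lemma~\ref{mat}, the pullback $P_\Sigma$ of $\Mat_{p^d}(P_\kk)$ to
$\Sigma$ is an invertible $(A',A)$-bimodule. Take $E$ with
$A=\End_\Sigma(E)$ as in Theorem~\ref{local}(i), and put
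$$
E'=P_\Sigma\otimes_AE .
$$
The functor $-\otimes_AE$ is an equivalence from finitely generated
projective right $A$-modules to summands of finite sums of copies of $E$.
As $P_\Sigma$ is a projective generator, $E'$ is reflexive, it has the
same indecomposable summands as $E$ up to multiplicity, and
$\End_\Sigma(E')\cong A'$. By Theorem~\ref{local}(ii), both modules have
rank $p^N$, and
$$
c(E)=p^{N-1}a,\qquad c(E')=p^{N-1}b
$$
with $a,b$ as in (i). Property (ii) holds because the summands are the
same.

The bimodule $P_\Sigma$ is pulled back from $X$. So the isomorphism class
of $E'$, like that of $E$, is fixed by $\Aut(K/F)$. Hence $a$ and $b$ are
fixed, and they lie in $\iota(\Lambda)$ by Lemma~\ref{irr}.

For (iii), the maps (\ref{maps}) induce maps
$\wt E\to\wt{E'}\to\wt E$ of vector bundles of equal rank. The
determinant of the composite is the pullback of the reduced norm $z$ of
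$y\cdot1$. The generic point of each $C\in\cC$ maps to the generic point
of some $D_\alpha$, and $D_\alpha$ has multiplicity one along $C$. So by
Lemmas~\ref{bez} and \ref{mat}, $z$ is non-zero on $\wt\Sigma$ and its
order along $C$ is at most $q=\kappa jp^{N-1}$. The determinant of the
first map thus vanishes on a divisor $\Gamma$ with
$$
0\leq\Gamma\leq\operatorname{div}(z),\qquad[\Gamma]=c(E')-c(E).
$$
Split each divisor into its exceptional part and the rest. Since
$\operatorname{div}(z)\cdot C=0$ and $C\cdot C=-2$, the non-exceptional
part of $\operatorname{div}(z)$ has degree at most $2q$ on $C$. Hence the
non-exceptional part of $\Gamma$ has degree between $0$ and $2q$. The
exceptional part of $\Gamma$ has degree between $-2q$ and $3q$, because
$C$ meets at most three other curves in $\cC$. Therefore
$|\Gamma\cdot C|\leq5q$, which is (iii).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm2} and \ref{thm3}]
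By Lemma~\ref{key}(i) there are $\xi\in\wh W\iota(\lambda)$ and
$\xi'\in\wh W\iota(\lambda')$ whose reductions modulo $p$ agree with those
of $a$ and $b$. Their coordinates $\xi\cdot C$ and $\xi'\cdot C$ lie in
$\Omega$.

If $C_1$ and $C_2$ have the same type, then $a\cdot C_1=a\cdot C_2$, so
$\xi\cdot C_1=\xi\cdot C_2$ by (\ref{lift}). Hence $\xi\in\iota(\t^*)$,
and Lemma~\ref{fold} gives $\xi=\iota(\mu)$ with $\mu\in W\lambda$. In
the same way $\xi'=\iota(\mu')$ with $\mu'\in W\lambda'$. Next, the number
$\xi'\cdot C-\xi\cdot C-(b-a)\cdot C$ maps to zero in $\F_p$. So it is
zero, by Lemma~\ref{key}(iii) and (\ref{lift}). Thus
\begin{equation}\label{diff}
\iota(\mu'-\mu)=b-a\in\iota(\Lambda).
\end{equation}
If $P$ comes from an isomorphism then $j=0$, so $a=b$ and $\mu=\mu'$.
This proves Theorem~\ref{thm2}.

In general (\ref{diff}) shows that $\mu'-\mu\in\Lambda$. Suppose that
$\langle\mu,\alpha^\vee\rangle\in\Z$ for a root $\alpha$, and choose
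$\beta\in\wh\Phi$ as in Lemma~\ref{fold}. Then
$a\cdot\beta=\langle\mu,\alpha^\vee\rangle+lp$ for some integer $l$. By
(\ref{diff}), also $b\cdot\beta=\langle\mu',\alpha^\vee\rangle+lp$. By
Lemma~\ref{key}(ii), the points $a/p$ and $b/p$ either both lie on the
hyperplane $\{v\mid v\cdot\beta=l\}$, or lie strictly on the same side of
it. So $\langle\mu,\alpha^\vee\rangle$ and
$\langle\mu',\alpha^\vee\rangle$ have the same sign. Hence $\mu$ and
$\mu'$ are aligned. Alignment is invariant under $W$, so
Theorem~\ref{thm3} follows.
\end{proof}

We record two consequences. The second shows that Feigin--Frenkel duality
between the principal $W$-algebras of types $B$ and $C$ has no analogue
among the universal affine $W$-algebras of other nilpotent elements.

\begin{cor}
If $(\g,e)$ is ordinary, then every automorphism of $H$ acts on $Z(\g)$ as
a diagram automorphism preserving the orbit of $e$.
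\end{cor}

\begin{proof}
By Theorem~\ref{thm2}, the induced automorphism of $\t^*/W$ agrees at each
point with one of these finitely many diagram automorphisms. As $\t^*/W$
is irreducible, it agrees with one of them everywhere.
\end{proof}

\begin{cor}
Suppose that the universal affine $W$-algebras $\mathscr W^\ell(\g,e)$ and
$\mathscr W^{\ell'}(\g',e')$, defined using the Dynkin gradings, are
isomorphic as graded vertex algebras. If $e$ is not regular, then the
pairs $(\g,e)$ and $(\g',e')$ are isomorphic.
\end{cor}

\begin{proof}
By \cite{DK}, the Zhu algebras attached to the gradings are $H$ and $H'$.
Apply Theorem~\ref{thm1}.
\end{proof}

Finally, Theorem~\ref{thm3} has a simple form for integral weights in
terms of the restricted arrangements of \cite[\S2]{BG}. Fix a set $J$ of
simple roots. Two integral weights whose stabilizer in $W$ is exactly
$W_J$ are aligned if and only if they lie in the same chamber of the
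restriction of the reflection arrangement to the fixed space of $W_J$.
By \cite[Lemma 11]{BG}, the orbits of $N_W(W_J)/W_J$ on these chambers
correspond to the sets of simple roots that are $W$-conjugate to $J$. So
the conjugacy class of the stabilizer need not determine the Morita
class.

\begin{example}\rm
Let $\g$ be of type $E_7$ and let $e$ be any non-regular nilpotent
element. The algebras $H_\lambda$ for $\lambda\in\Lambda$ fall into
exactly $2^7$ Morita classes, one for each set of simple roots. Take $J$
of type $A_3+A_2$. By \cite[Example 12]{BG}, the restricted arrangement
has $12$ chambers, forming three orbits. So the integral weights with
stabilizer of this type give exactly three Morita classes.
\end{example}

\section{Central quotients for $\mathfrak{sl}_r(\C)$ and Kleinian
singularities}

We finish by writing out two families explicitly. Let
$\g=\mathfrak{sl}_r(\C)$ with $r\geq2$, and let $e$ be non-regular.
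Represent weights by tuples $(\lambda_1,\dots,\lambda_r)$ modulo a common
shift. The diagram automorphism preserves every nilpotent orbit and acts
on $\t^*/W$ as $-1$. So $H_\lambda\cong H_\mu$ if and only if $\mu$ can be
turned into $\lambda$ by a permutation, a common shift and possibly a
common change of sign. The two algebras are Morita equivalent if and only
if, after such operations,
$$
\lambda_i-\mu_i\in\Z\ \text{ for all }i,\qquad
\operatorname{sgn}(\lambda_i-\lambda_j)=\operatorname{sgn}(\mu_i-\mu_j)
\ \text{ whenever }\lambda_i-\lambda_j\in\Z .
$$

\begin{example}\rm
For $e$ subregular, $H_\lambda$ is by \cite[\S7]{P1} the algebra with
generators $x,y,t$ and relations
$$
[t,x]=x,\qquad[t,y]=-y,\qquad yx=v(t),\qquad xy=v(t-1),
$$
where $v(t)=\prod_i(t-\lambda_i)$. These are the algebras of \cite{H2}, so
the criterion above settles Hodges' problem for all polynomials $v$ of
degree at least two, including those with repeated roots. For instance,
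the roots $(0,0,1,2)$ and $(0,3,5,5)$ give Morita equivalent algebras that
are not isomorphic. The roots $(0,1,1,2)$ give an algebra that is not
Morita equivalent to these.
\end{example}

More generally, let $\g$ be simply laced and $e$ subregular. The algebras
$H_\lambda$ are then exactly the noncommutative deformations of the
corresponding Kleinian singularity constructed by Crawley-Boevey and
Holland \cite{CBH}; see \cite{Lo2}. Every diagram automorphism preserves
the subregular orbit. So two of these algebras are isomorphic if and only
if the singularities have the same type and the weights are conjugate
under the full automorphism group of the root system. They are Morita
equivalent if and only if the types agree and one weight is aligned with
a conjugate of the other under that group.

\end{document}
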